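# Bigeodesics and coexistence in long-range first-passage percolation on square lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Join every two vertices $x,y\in\mathbb Z^d$ by an edge with an independent exponential passage time of mean $\|x-y\|^\alpha$, where $\alpha>d$. Chatterjee and Dey showed that the growth of the resulting random metric changes at $\alpha=2d$ and $\alpha=2d+1$. We show that its infinite geodesics undergo a further transition, near $\alpha=1.315\,d$. Doubly infinite geodesics exist for $\alpha\le 1.3\,d$. They do not exist for $4d/3\le\alpha<2d+1$. For $d\ge2$ their absence extends into the linear growth regime, to all $\alpha<2d+2$. We also find three regimes for competing infections: (i) for $\alpha\in(d,2d)$ they can coexist even at unequal speeds, (ii) for $\alpha\in(2d,2d+1)$ they cannot coexist even at equal speeds, and (iii) for $\alpha>2d+1$ coexistence at equal speeds is possible again.

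## 1. Introduction

In long-range first-passage percolation (LRFPP) every pair of lattice points carries a random passage time, which is typically large when the points are far apart. Chatterjee and Dey [11] determined how fast the balls of the induced metric grow. This paper concerns the paths along which they grow.

Two questions have guided the study of such paths in the nearest-neighbor model. Is there a doubly infinite geodesic? Can two competing infections both spread forever? The expected answers there are "no" and "only at equal speeds". We show that in LRFPP each answer fails in some range of parameters. We also confirm the first one, in every dimension $d\ge2$, for a family of models with linear growth.

### 1.1. Infinite geodesics in first-passage percolation

The question of whether doubly infinite geodesics, or *bigeodesics*, exist is attributed to Furstenberg in [21]. In the plane, Licea and Newman [23] and Damron and Hanson [13] obtained partial results, and exactly solvable models were treated in [4, 5]. A recent preprint [25] rules out bigeodesics for i.i.d. continuous weights on $\mathbb Z^2$ under a moment condition. In higher dimensions, Alexander [2] excluded them under unproved hypotheses on fluctuations and curvature. On hyperbolic graphs they do exist [6]. For independent, translation invariant, continuous weights on $\mathbb Z^d$, we know of no earlier example with bigeodesics when $d\ge2$, and of no unconditional proof of their absence when $d\ge3$.

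Two infections of equal speed on $\mathbb Z^d$ coexist with positive probability [17, 14, 20]. Häggström and Pemantle [18] proved that coexistence is impossible for all but countably many speed ratios, and conjectured that the ratio $1$ is the only exception.

### 1.2. Long-range first-passage percolation

By [11], LRFPP balls grow at a stretched exponential rate for $\alpha\in(d,2d)$, at a superlinear polynomial rate for $\alpha\in(2d,2d+1)$, and linearly for $\alpha>2d+1$. Hallatschek and Fisher [19] found the same picture independently. The first regime parallels the behavior of graph distances in long-range percolation [7, 27], whose sharp asymptotics involve a periodic factor [9, 8]. Paulose and Hallatschek [26] predicted from simulations and heuristics that the tail of the dispersal kernel decides whether genetic diversity survives. For $d=1$ and $\alpha>3$, geodesics must pass through a stationary sequence of hubs [12], and joining consecutive hubs gives a bigeodesic.

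### 1.3. Our Model

Fix $d\ge1$ and $\alpha>d$, and let $\|\cdot\|$ be the $\ell_1$-norm. Each edge $e=\langle xy\rangle$ of the complete graph on $\mathbb Z^d$ has *length* $\|e\|=\|x-y\|$ and an independent exponential *passage time* $W_e$ of rate $\|e\|^{-\alpha}$. The passage time of a path is the sum over its edges, and $T(x,y)$ is the infimum over paths from $x$ to $y$. Put
$$\mathcal B_t=\{x:T(0,x)\le t\},\qquad g(t)=\mathbb E|\mathcal B_t|.$$

Almost surely all balls are finite (Lemma 2.1), so any two vertices are joined by a unique fastest path, their *geodesic*. A *ray* is a one-sided infinite path all of whose finite subpaths are geodesics. A *bigeodesic* is a two-sided infinite path with the same property. Two rays *coalesce* if they differ in finitely many vertices.

### 1.4. LRFPP as a competition model

Place infections of types $1,\dots,m$ at distinct source vertices. Type $i$ has speed $\lambda_i$, meaning that it crosses $e$ in time $W_e/\lambda_i$. A vertex keeps the first type that reaches it and transmits only that type. This is the long-range multi-type Richardson model. The types *coexist* if each of them infects infinitely many vertices. We normalize the smallest speed to be $1$ and call the largest $\Lambda$.

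### 1.5. Main Results

**Theorem 1.1 (Existence of bigeodesics).** *Let $d\ge1$ and $d<\alpha\le1.3\,d$. Almost surely bigeodesics exist, and the vertices lying on them have positive density.*

*Moreover, if $r\ge2$ and $0<\alpha/d-1<r^r/(r+1)^{r+1}$, then with positive probability there are $r$ rays from the origin, any two of which form a bigeodesic.*

**Theorem 1.2 (Absence of bigeodesics).** *Suppose that $d\ge1$ and $4d/3\le\alpha<2d+1$, or that $d\ge2$ and $2d+1\le\alpha<2d+2$. Then almost surely there is no bigeodesic.*

The change between these two behaviors occurs inside the stretched exponential regime. To locate it, define for $\alpha\in(d,2d)$
$$\theta=\frac d\alpha,\qquad \eta=\log_2(2\theta)\in(0,1),\qquad \kappa=\frac{\alpha-d}{d},\qquad \Psi(\alpha)=\log\kappa+\eta\log\frac{27}4 .$$
The function $\Psi$ has a single zero in $(d,2d)$, at $\alpha_*=1.315\ldots\times d$. Proposition 3.1 provides a concave function $H$ with $\log g(t)\sim H(t)$ and $H(2t)=2^\eta H(t)$. We measure its deviation from a pure power by
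$$\Omega=\frac{\sup_{t>0}H(t)t^{-\eta}}{\inf_{t>0}H(t)t^{-\eta}} .$$

**Theorem 1.3 (Location of the transition).** *Let $\alpha\in(d,2d)$. Then $0\le\log\Omega<0.0151$, and:*

1. *if $\Psi(\alpha)<-\log\Omega$, the origin lies on a bigeodesic with positive probability;*
2. *if $\Psi(\alpha)>\log\Omega$, almost surely there is no bigeodesic.*

So the periodic factor in $H$ is the only source of the gap between $1.3\,d$ and $4d/3$. If that factor is constant, the transition is exactly at $\alpha_*$.

Our last result shows that coexistence disappears and then returns as $\alpha$ increases.

**Theorem 1.4 (Competition and rays).** *Let $d\ge1$.*

1. *Let $\alpha\in(d,2d)$. Consider any number of types, with*
$$\Lambda<\frac{\alpha^2}{4d(\alpha-d)}.$$
*The sources can be placed so that the probability of coexistence is arbitrarily close to $1$. Almost surely there are infinitely many pairwise non-coalescing rays.*
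2. *Let $\alpha\in(2d,2d+1)$. For all sources and all speeds, almost surely only one type infects infinitely many vertices. Almost surely exactly one ray starts at each vertex, and all rays coalesce.*
3. *Let $\alpha>2d+1$. Two types of equal speed coexist with positive probability for suitable sources. Almost surely there are two disjoint rays.*

The bound on $\Lambda$ in part 1 exceeds $1$ throughout $(d,2d)$ and diverges as $\alpha\downarrow d$. Hence the analogue of the Häggström–Pemantle theorem fails in this whole regime. Part 3 follows by the argument of Garet and Marchand [14] and is included to complete the picture.

### 1.6. Heuristics behind the thresholds

Let $\alpha<2d$. At time $t$ a ball has volume about $e^{H(t)}$ and typical radius $R(t)=e^{H(t)/d}$. It emits an edge of length $R(L)$ as soon as $H(t)>\kappa H(L)$.

Try to build a bigeodesic by adding pieces alternately at its two ends, and let $L_k$ be the total duration after $k$ pieces. Piece $k$ must be attached by an edge longer than $R(L_k)$, since otherwise there is a shortcut. The next piece on the same side is piece $k+2$. So piece $k$, which lasts for time $L_k-L_{k-1}$, has to find an edge of length $R(L_{k+2})$. For $H(t)=t^\eta$ and $L_k=q^k$ this requires
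$$\kappa<\big((q-1)/q^3\big)^\eta .$$
The best choice is $q=3/2$, which gives $\kappa<(4/27)^\eta$, that is, $\Psi<0$. For a one-sided path the same computation gives $\kappa<4^{-\eta}$. This holds strictly for all $\alpha\in(d,2d)$, and a slower infection can use the slack to keep jumping ahead of a faster one.

For larger $\alpha$ we use a counting argument. Every long geodesic must use long edges. A vertex of a bigeodesic therefore lies on the geodesic between two long edges, and there are too few such pairs to cover a positive fraction of the lattice.

### 1.7. Discussion and Open Problems

The following questions are not settled here.

(a) Is there a single critical value in $(1.3\,d,\,4d/3)$?

(b) Are bigeodesics absent for $d\ge2$ and $\alpha\ge2d+2$, and for $d=1$ and $\alpha=3$?

(c) What is the largest speed ratio allowing coexistence when $\alpha<2d$? Is coexistence possible at $\alpha=2d$ or $\alpha=2d+1$?

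### 1.8. Organization of the paper

Section 2 collects estimates, and Section 3 constructs $H$. Section 4 builds bigeodesics and coexisting infections. Sections 5 and 6 contain the two arguments against bigeodesics. Section 7 finishes the proof of Theorem 1.4.

## 2. Notations and Estimates

Write $Q(x,\rho)=\{y\in\mathbb Z^d:\|y-x\|\le\rho\}$. The *total length* of a path is the sum of the lengths of its edges. Constants $c,C>0$ may depend on $\alpha$, $d$ and any parameters held fixed. "With high probability" means with probability tending to $1$. Set
$$\gamma=\min\{(\alpha-2d)_+,1\}.$$
The weights are ergodic under translations, so translation invariant events have probability $0$ or $1$.

The first two lemmas are versions of estimates in [11, Sections 2 and 4].

**Lemma 2.1.** *There is a constant $K$ such that, for $t\ge1$ and $x\ne0$, the probability that some self-avoiding path from $0$ to $x$ has passage time at most $t$ and more than $Kt$ edges is at most $e^{-t}\|x\|^{-\alpha}$. Also $g(t)\le Ce^{Ct}$.*

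*Proof.* A self-avoiding path with $k$ edges has passage time at most $t$ with probability at most $\frac{t^k}{k!}\prod\|e\|^{-\alpha}$. If it ends at $x$, one of its edges has length at least $\|x\|/k$. Sum over the position of this edge and over the other $k-1$ displacements. The expected number of such paths is then at most $\|x\|^{-\alpha}(bt)^k/k!$ for a constant $b$. Summing over $k$ gives both claims, with $K=eb+1$. ∎

**Lemma 2.2.**

(a) *If $\alpha<2d$, then $\mathbb P(T(0,x)>s)\le e^{-cs}$ for all $s\ge C(\log(2+\|x\|))^{1/\eta}$.*

(b) *If $\alpha>2d$, then $\mathbb P(T(0,x)>s\|x\|^\gamma)\le Ce^{-cs}$ for all $s>0$.*

*Proof.* Let $T^\circ(x,y)$ be the passage time using only paths in $Q(x,2\|x-y\|)$. Let $\|x\|=n$ and $1\le\rho\le n/5$, and let $\langle uv\rangle$ be the fastest edge from $Q(0,\rho)$ to $Q(x,\rho)$. Then
$$T^\circ(0,x)\le T^\circ(0,u)+W_{\langle uv\rangle}+T^\circ(x,v).$$
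Given $(u,v)$, the three terms are independent, and the middle one is exponential with rate at least $c\rho^{2d}n^{-\alpha}$.

For (a), take $\rho=n^{\alpha/2d}$ when $n$ exceeds a large constant $n_0$. Put $\phi(n)=2\max_{\|x\|\le n}\mathbb Ee^{\lambda T^\circ(0,x)}$. For small $\lambda>0$ we have $\phi(n_0)<\infty$ and $\phi(n)\le\max\{\phi(n_0),\phi(n^{\alpha/2d})^2\}$. Hence $\log\phi(n)\le C(\log(2+n))^{1/\eta}$, and Markov's inequality applies.

For (b), let $M(n)$ be the maximum over $\|x\|\le n$ of the Orlicz norm $\inf\{a:\mathbb Ee^{T(0,x)/a}\le2\}$. If $\alpha<2d+1$, take $\rho=n/A$ with $A\ge5$ and $2A^{-\gamma}<1$. Then $M(n)\le Cn^\gamma+2M(n/A)$, so $M(n)\le C'n^\gamma$. If $\alpha\ge2d+1$, a nearest-neighbor path gives $M(n)\le Cn$. ∎

Passage times are stochastically increasing in $\alpha$. Thus part (b) and a union bound show that, for every $\alpha>d$ and $\varepsilon>0$, with high probability as $\ell\to\infty$,
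$$T(x,y)\le\max\{\|x-y\|,\ell\}^{\gamma+\varepsilon}\quad\text{for all }x\in Q(0,\ell^3),\ y\in\mathbb Z^d. \tag{2.1}$$

For $\Lambda\ge1$, call an edge $e=\langle xy\rangle$ *$\Lambda$-direct* if $W_e\le\Lambda T(x,y)$. Every edge of a geodesic is $1$-direct.

**Lemma 2.3.** *The edge $e=\langle xy\rangle$ is $\Lambda$-direct with probability at most $\Lambda\|e\|^{-\alpha}\,\mathbb ET(x,y)$. Almost surely every vertex meets only finitely many $\Lambda$-direct edges.*

*Proof.* Write $T(x,y)=\min\{W_e,\tilde T\}$, where $\tilde T$ is the passage time avoiding $e$. By independence,
$$\mathbb P(W_e\le\tilde T)=\int_0^\infty\|e\|^{-\alpha}\,\mathbb P(W_e>s)\,\mathbb P(\tilde T>s)\,ds=\|e\|^{-\alpha}\,\mathbb ET(x,y).$$
The distribution function of $W_e$ is concave, so $\mathbb P(W_e\le\Lambda\tilde T)\le\Lambda\,\mathbb P(W_e\le\tilde T)$. The bound is summable in $y$, because $\mathbb ET(x,y)\le C\|e\|^{\gamma+\varepsilon}$ for every $\varepsilon>0$ and $\alpha-\gamma>d$. ∎

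By König's lemma, any sequence of geodesics from a fixed vertex to targets tending to infinity has a subsequence converging to a ray.

The next lemma is a form of the self-bounding estimates of [27, 11]. A *class* of edges is a random set $\{e:W_e\le w(\|e\|)\}$, where $w\ge0$ is a deterministic function. Its *intensity* is the expected number of its edges at a vertex. Put $\Gamma(t)=\max_{0\le s\le t+1}g(s)g(t+1-s)$.

**Lemma 2.4.** *Fix $k$ classes with intensities $p_1,\dots,p_k$. Consider self-avoiding paths from $0$ made of $k+1$ possibly empty stretches, with passage times at most $s_0,\dots,s_k$, separated by single edges from the respective classes. The expected number of endpoints of such paths is at most $\prod_i g(s_i)\prod_ip_i$. Moreover, for $t\ge1$,*
$$\mathbb P(T(0,x)\le t)\le Ct^{\alpha+2}\,\Gamma(t)\,\|x\|^{-\alpha}, \tag{2.2}$$
$$\mathbb E\,\big|\{x\in\mathcal B_t:\text{the geodesic from $0$ to $x$ leaves }Q(0,\rho)\}\big|\le Ct^{\alpha+2}\,\Gamma(t)\,\rho^{d-\alpha}+Ce^{-t}. \tag{2.3}$$

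*Proof.* Fix the endpoints of all the stretches. The $2k+1$ required events occur disjointly. Apply the van den Berg–Kesten inequality (see [3] for general product spaces) and sum over the endpoints. This proves the first claim.

For the other two, Lemma 2.1 lets us restrict to geodesics with at most $Kt$ edges. Such a geodesic contains an edge $\langle uv\rangle$ of length at least $\|x\|/Kt$ in (2.2), and at least $\rho/Kt$ in (2.3). For some integer $0\le j\le t$, the events $\{T(0,u)\le j+1\}$, $\{W_{\langle uv\rangle}\le t\}$ and $\{T(v,x)\le t-j\}$ occur disjointly. The middle one has probability at most $t\|u-v\|^{-\alpha}$. Sum over $j,u,v$, and for (2.3) also over $x$. ∎

The last estimate uses the entropy bound familiar from greedy paths [24, 15].

**Lemma 2.5.** *Let $\alpha>2d$, $1\le\ell\le n$ and $s>0$. The probability that some self-avoiding path from $0$, with all edges of length at most $\ell$, has total length at least $n$ and passage time at most $sn\ell^{\gamma-1}$ is at most*
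$$Cs\sum_{0\le j\le\log_2\ell}(j+1)^{2d}\,2^{-j(1-\gamma)} .$$

*Proof.* Shorten the path so that its total length lies in $[n,2n]$. Call $e$ *fast* if $W_e\le2s\ell^{\gamma-1}\|e\|$. The fast edges of the path have total length at least $n/2$. Put $\ell_j=2^{-j}\ell$. Fast edges with length in $(\ell_j/2,\ell_j]$ have intensity
$$p_j\le Cs\ell^{\gamma-1}\ell_j^{d+1-\alpha}\le Cs\,2^{-j(1-\gamma)}\ell_j^{-d}.$$

Let $w_j=1/(4(j+1)^2)$, so that $\sum_j w_j<1/2$. For some $j\le\log_2\ell$ the path contains at least $k=\lceil w_jn/\ell_j\rceil$ of these edges. The displacements of the $k$ stretches preceding the first $k$ of them have norms summing to at most $2n$. They can therefore be chosen in at most $(Cn/k)^{dk}$ ways. The probability for this $j$ is thus at most $(Cp_j\ell_j^dw_j^{-d})^k$, and hence at most $Cp_j\ell_j^dw_j^{-d}$. Sum over $j$. ∎

## 3. Sharp Growth in the Stretched Exponential Regime

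In Sections 3–5 we assume $\alpha\in(d,2d)$. We need a single function that controls both the expected volume and the upper tail of distances. For typical graph distances in long-range percolation, the corresponding function was found by a different method in [9, 8].

**Proposition 3.1.** *There is a concave, strictly increasing function $H:(0,\infty)\to(0,\infty)$ with $H(2t)=2^\eta H(t)$ such that, with $R(t)=e^{H(t)/d}$, the following hold.*

(a) *As $t\to\infty$, $g(t)=R(t)^{d+o(1)}$ and $\Gamma(t)\le R(t)^{\alpha+o(1)}$.*

(b) *For every $\varepsilon>0$ there is $c>0$ such that, for large $t$ and all $\|x\|\le R(t)$,*
$$\mathbb P(T(0,x)>(1+\varepsilon)t)\le e^{-ct}.$$

(c) *$\log\Omega\le(\log2)^2/32<0.0151$.*

We set $H(0)=0$. By concavity, $H(\lambda t)\le\lambda H(t)$ for $\lambda\ge1$.

*Proof.* **Step 1: definition of $H$.** The function $h=\log g$ is continuous. Let $\hat h$ be its least concave majorant on $[0,\infty)$, which is finite by Lemma 2.1. For $A\ge1$ we have $\sum_x\min\{1,A\|x\|^{-\alpha}\}\le CA^\theta$. So (2.2) gives
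$$h(t)\le2\theta\,\hat h\big((t+1)/2\big)+C\log(2+t).$$
The right side is concave, so it also bounds $\hat h$. Since $\hat h(t+\frac12)-\hat h(t)$ is bounded,
$$\hat h(2t)\le2^\eta\hat h(t)+C\log(2+t).$$
Hence $H(u)=\lim_n2^{-n\eta}\hat h(2^nu)$ exists. It is concave and satisfies $H(2u)=2^\eta H(u)$. It is positive, because $h(t)\ge ct^\eta$ for large $t$ by Lemma 2.2(a). Being concave and unbounded, it is strictly increasing.

The convergence is locally uniform, so $\hat h(t)\sim H(t)$. This gives the upper bound on $g$ in (a). It also gives $\log\Gamma(t)\le2\hat h((t+1)/2)\sim H(t)/\theta$, which is the bound on $\Gamma$.

**Step 2: a convex set.** Say that events indexed by $n$ hold *overwhelmingly* if they fail with probability at most $\exp(-c2^n)$ for large $n$. As $\eta<1$, this property survives union bounds over $\exp(O(2^{n\eta}))$ events.

Call a pair $(u,v)$ of positive numbers *attainable* if, for all $u'>u$ and $v'<v$, the event $T(0,x)\le2^nu'$ holds overwhelmingly, uniformly over $\|x\|^d\le\exp(2^{n\eta}v')$. The attainable pairs form a closed subset of $(0,\infty)^2$, and $(u,v)$ is attainable if and only if $(2u,2^\eta v)$ is.

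If $(u_1,v_1)$ and $(u_2,v_2)$ are attainable, then so is $(u_1+u_2,\theta(v_1+v_2))$. This is trivial unless $\max_i v_i<\theta(v_1+v_2)$. In that case take $v'$ with $\max_i v_i<v'<\theta(v_1+v_2)$, and then $v_i'<v_i$ with $v'<\theta(v_1'+v_2')$. Put $\rho_i^d=\exp(2^{n\eta}v'_i)$. Overwhelmingly, all of $Q(0,\rho_1)$ is reached from $0$, and all of $Q(x,\rho_2)$ from $x$, in the allowed times. If these two sets are disjoint, the edges between them have total rate at least $\exp(c2^{n\eta})$. So overwhelmingly one of these edges has passage time at most $1$, which proves the claim.

Since $2^\eta=2\theta$, the attainable set is closed under midpoints, and hence convex.

We will show that $(a,H(a))$ is attainable for every $a>0$. The scaling relation prevents $H$ from being affine on any interval $[u,4u]$. By convexity it therefore suffices to treat points $a$ such that $H$ is not affine on any neighborhood of $a$.

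**Step 3: such points are attainable.** The function $\hat h$ is affine on every interval where $h<\hat h$. So there are times $a_n\sim2^na$ with $h(a_n)=\hat h(a_n)$. With $\rho_n=R(2^na)$ we have
$$g(a_n)=\rho_n^{d+o(1)},\qquad\rho_{n+1}^\alpha=\rho_n^{2d}.$$
Let $Z_n(y)$ be the set of vertices reached from $y$ within time $a_n$ by paths in $Q(y,\sigma_n)$. By (2.3) we can choose $\sigma_n=\rho_n^{1+o(1)}\ge2\rho_n$ so that $\mathbb E|Z_n(y)|\ge g(a_n)/2$. Since $|Z_n(y)|\le C\sigma_n^d$,
$$\mathbb P\big(|Z_n(y)|\ge g(a_n)/4\big)\ge\rho_n^{-o(1)}. \tag{3.1}$$

Let $S_0=Q(0,\rho_n)$. Let $S_{j+1}$ consist of the vertices of $Q(0,\rho_{n+j+1})$ reached from $S_j$ within time $a_{n+j}+1$ by paths in $Q(0,\sigma_{n+j+1})$. We claim that for each fixed $j$, overwhelmingly $|S_j|\ge\rho_{n+j}^{d-o(1)}$.

Assume this for $j$ and put $m=n+j$. Condition on the edges inside $Q(0,\sigma_m)$, which determine $S_j$, and suppose that $S_j$ has the claimed size. For $\rho_{m+1}/2\le\|y\|\le\rho_{m+1}$, let $E_y$ be the event that an edge of passage time at most $1$ joins $S_j$ to $Z_m(y)$. It implies $y\in S_{j+1}$. By (3.1) and the identity $\rho_{m+1}^\alpha=\rho_m^{2d}$, its conditional probability is at least $\rho_m^{-o(1)}$.

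Split these $y$ into residue classes modulo $\lceil3\sigma_m\rceil\mathbb Z^d$. Each class has at least $\rho_m^c$ members. Within a class the events $E_y$ depend on disjoint sets of edges, so they are conditionally independent. Chernoff's bound in each class proves the claim for $j+1$.

By Lemma 2.2(a), overwhelmingly $S_0\subset\mathcal B_{C_02^n}$, where $C_0$ does not depend on $j$. Thus for $s=(C_0+2^ja)2^n$, overwhelmingly
$$|\mathcal B_s\cap Q(0,\rho_{n+j})|\ge\rho_{n+j}^{d-o(1)}. \tag{3.2}$$

For small $\varepsilon>0$, write $W_e=\min\{W'_e/(1-\varepsilon),\,W''_e/\varepsilon\}$, where $W'$ and $W''$ are independent copies of $W$. Let $\|x\|\le\rho_{n+j+1}^{1-\varepsilon}$, and apply (3.2) to $W'$ around $0$ and around $x$. Either the two sets meet, or the variables $W_e''/\varepsilon$ between them have total rate at least $\rho_n^c$. So overwhelmingly $T(0,x)\le2s/(1-\varepsilon)+1$.

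Letting $\varepsilon\to0$ and rescaling shows that $(a+C_02^{-j},H(a))$ is attainable. Now let $j\to\infty$.

Part (b) follows by using finitely many values of $a$, and it implies the lower bound on $g$ in (a).

**Step 4: the oscillation.** Let $t_0$ maximize $H(t)t^{-\eta}$. Every $t\in[t_0,2t_0]$ equals $t_0\mathbb EX$ for a random variable $X\in\{1,2\}$. By concavity,
$$\frac{H(t)t^{-\eta}}{H(t_0)t_0^{-\eta}}\ge\frac{\mathbb EX^\eta}{(\mathbb EX)^\eta}.$$
The function $f(\lambda)=\log\mathbb EX^\lambda$ satisfies $f(0)=0$ and $f''\le(\log2)^2/4$. Hence $\eta f(1)-f(\eta)\le\eta(1-\eta)(\log2)^2/8$, which proves (c). ∎

## 4. Multi-scale Construction of Infinite Geodesics

Fix an integer $r\ge1$ and a number $\Lambda\ge1$. Put $D_r=(r+1)^{r+1}/r^r$, so that $D_1=4$ and $D_2=27/4$. Assume that
$$\inf_{s>0}\frac{H(s)}{H(D_r\Lambda s)}>\kappa. \tag{4.1}$$
Choose $\delta>0$ so small that $d\delta<(2\theta-1)(\alpha-d)$ and
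$$(1-\delta)H(s)-(1+\delta)\kappa H(D_r\Lambda s)\ge\delta H(s)\quad\text{for all }s>0. \tag{4.2}$$
For large $t$ and $k\ge0$, set
$$L_k=(1+1/r)^k\,t,\qquad s_k=\frac{L_k}{r+1},\qquad \ell_k=R(\Lambda L_k)^{1+\delta}.$$
Then $L_{k+r}=D_rs_k$ and $s_0+\dots+s_k\le L_k-2$. Also $\inf_k\ell_{k+1}/\ell_k\to\infty$ as $t\to\infty$.

Let $v_0=0$. For $1\le i<r$ fix a vertex $v_i$ with $\ell_i\le\|v_i\|\le2\ell_i$. Condition on the *initial edges* $\langle0v_i\rangle$ having passage time at most $1$. When $r=1$ there is no conditioning.

For $k=0,1,\dots$ in turn, put $Q_k=Q(v_k,\ell_k/10)$. Let $\pi_k$ be the fastest path that starts at $v_k$, moves within $Q_k$, and then crosses one final edge with length in $[\ell_{k+r},2\ell_{k+r}]$. Call its last vertex $v_{k+r}$, and let $P_k\subset Q_k$ be the set of its other vertices.

Finally, let $X$ be a deterministic set of at most $m$ vertices with norms in $[\ell_0,2m\ell_0]$, where $m$ is fixed. By induction, $0.9\,\ell_k\le\|v_k\|\le2.1\,\ell_k$ for $k\ge1$ when $t$ is large. Therefore
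$$\operatorname{dist}\big(Q_k,\;X\cup Q_0\cup\dots\cup Q_{k-1}\big)\ge\ell_k/2. \tag{4.3}$$

**Proposition 4.1.** *With high conditional probability as $t\to\infty$, the following hold for all $k\ge0$.*

(a) *The path $\pi_k$ has passage time at most $s_k$ and at most $Ks_k$ edges.*

(b) *No path of passage time at most $\Lambda L_k$ joins $P_k$ to $X\cup P_0\cup\dots\cup P_{k-1}$ while avoiding the initial edges and the edges of $\pi_0,\dots,\pi_k$.*

*Proof.* Step $k$ examines the edges inside $Q_k$, and the edges leaving $Q_k$ with length in $[\ell_{k+r},2\ell_{k+r}]$. None of these is an initial edge or was examined earlier. So they have their original law given the earlier steps.

By Proposition 3.1(b), except with probability $e^{-cs_k}$, every vertex within distance $R(s_k)^{1-\delta}$ of a given vertex is reached from it by time $s_k-1$. Since $\ell_k\ge R(2s_k)=R(s_k)^{2\theta}$, the estimate (2.3) shows that the expected number of these vertices whose geodesic travels farther than $\ell_k/10$ is at most
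$$R(s_k)^{d-(2\theta-1)(\alpha-d)+o(1)}.$$
Apply Markov's inequality and recall the choice of $\delta$. Except with probability $\exp(-cL_k^\eta)$, at least $ce^{(1-\delta)H(s_k)}$ vertices are reached from $v_k$ inside $Q_k$ by time $s_k-1$.

By (4.2), the admissible final edges at these vertices have total rate at least
$$c\,e^{(1-\delta)H(s_k)}\,\ell_{k+r}^{d-\alpha}\ge c\,e^{\delta H(s_k)}.$$
Together with Lemma 2.1, this shows that (a) fails at step $k$ with probability at most $\exp(-cL_k^\eta)$.

For (b), condition on the paths $\pi_0,\dots,\pi_k$, on the weights of their edges, and on the weights of the initial edges. Suppose that (a) holds up to step $k$. The event that these paths were selected says that all their competitors are slower, so it is increasing in the remaining weights. The failure of (b) is decreasing in those weights.

By Harris's inequality, the conditional probability of failure is at most $\sum_{x,y}\mathbb P(T(x,y)\le\Lambda L_k)$. Here the sum runs over the at most $CL_k^2$ relevant pairs of vertices, and the probabilities are unconditioned. By (2.2), (4.3) and Proposition 3.1(a), the sum is at most
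$$\ell_k^{-\alpha}R(\Lambda L_k)^{\alpha+o(1)}\le\exp(-cL_k^\eta).$$
Finally, $\sum_k\exp(-cL_k^\eta)\to0$ as $t\to\infty$. ∎

Let $\Pi$ be the tree formed by the initial edges and all the $\pi_k$. It has $r$ infinite arms, and arm $i$ has vertex set $P_i\cup P_{i+r}\cup\cdots$ for $0\le i<r$. Under (a), any two vertices of $P_0\cup\dots\cup P_k$ are joined in $\Pi$ within time $L_k$.

### 4.1. Proofs of Theorem 1.3(1) and Theorem 1.1

Take $\Lambda=1$, $r\ge2$ and $X=\emptyset$. Assume (4.1), and work on the event of Proposition 4.1.

We claim that the geodesic between vertices of different arms passes through $0$. If it does not, then two of its consecutive visits to $\Pi$ are nonzero vertices in different arms, say $x\in P_i$ and $y\in P_k$ with $i<k$. The only edges of $\Pi$ between different arms contain $0$. So the part of the geodesic between $x$ and $y$ uses no edge of $\Pi$. Its passage time is $T(x,y)\le L_k$, contradicting (b).

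Along a subsequence of $n$, the geodesics from $0$ to $v_{nr},\dots,v_{nr+r-1}$ converge to $r$ rays. By the claim, any two of these form a bigeodesic. The conditioning event has positive probability, so such rays exist with positive probability.

For $r=2$, the infimum in (4.1) is at least $\Omega^{-1}(4/27)^\eta$. This proves Theorem 1.3(1).

We have $\Psi'(\alpha)=\frac1{\alpha-d}-\frac1\alpha\log_2\frac{27}4$, which is positive on $(d,3d/2]$. Direct evaluation gives
$$\Psi(1.3\,d)<-0.017,\qquad\Psi(4d/3)>0.018. \tag{4.4}$$
By Proposition 3.1(c), Theorem 1.3(1) therefore applies to all $\alpha\le1.3\,d$. The ergodic theorem gives the first assertion of Theorem 1.1. The second follows because the infimum in (4.1) is at least $1/D_r$. ∎

### 4.2. Proof of Theorem 1.4(1)

Take $r=1$. We have $H(4\Lambda s)\le4\theta^2\Lambda H(s)$ and $4\theta^2\kappa=4d(\alpha-d)/\alpha^2$. So the hypothesis on $\Lambda$ implies (4.1).

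Place the $m$ sources on a coordinate axis with spacing $\lceil\ell_0\rceil$. Translate one of them to $0$, and let $X$ be the set of the others. Let $\tau(y)$ be the infection time of $y$. All speeds are at least $1$, so
$$\tau(y)\le\tau(x)+T(x,y)\quad\text{for all }x,y. \tag{4.5}$$

On the event of Proposition 4.1, suppose that some vertex of $\Pi$ is infected by a type originating in $X$. Let $y\in P_k$ be the first vertex of $\Pi$ on its infection path. By (4.5), $\tau(y)\le T(0,y)\le L_k$. So the infection path from $X$ to $y$ has passage time at most $\Lambda L_k$. It uses no edge of $\Pi$, which contradicts (b). Hence the type started at $0$ infects all of $\Pi$.

A union bound over the $m$ sources gives coexistence with high probability.

At equal speeds infection paths are geodesics, so coexistence produces $m$ disjoint rays. By ergodicity, such rays exist almost surely for every $m$. ∎

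## 5. Optimality of the Construction

A general bigeodesic need not alternate sides or follow a geometric sequence of scales. It may also profit from having many choices at one scale to find a rare edge at a later scale. We show that none of this improves on the constant $27/4$.

**Proof of Theorem 1.3(2).** The hypothesis says that $D_0:=(\Omega/\kappa)^{1/\eta}<27/4$. Choose $\varepsilon\in(0,1)$ with $D:=(1+\varepsilon)^2D_0<27/4$. Let $J$ be a large integer, to be chosen independently of $t$. Put
$$M=(1+\varepsilon)^J,\qquad t_j=(1+\varepsilon)^jt,\qquad w(\ell)=t+C(\log(2+\ell))^{1/\eta},$$
with $C$ as in Lemma 2.2(a). The following events have high probability as $t\to\infty$.

* **(E1)** Every self-avoiding path from $0$ of passage time at most $t_{J+1}$ has at most $Kt_{J+1}$ edges.
* **(E2)** For $x\in Q(0,R(2t_J))$ and all $y$, we have $T(x,y)\le w(\|x-y\|)$. If in addition $\|x-y\|\le t^2R(t_j)$ with $0\le j\le J$, then $T(x,y)\le t_{j+1}$.
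* **(E3)** Suppose that a self-avoiding path from $0$ consists of $k\le J+1$ stretches, each followed by one edge. Suppose that stretch $i$ has passage time $s_i\le t_{J+1}$, and that the edge $e$ after it satisfies $W_e\le w(\|e\|)$ and $\|e\|>R(t_{j_i})$, where $0\le j_i\le J$. Then
$$\sum_{i=1}^k\big[H(s_i)-\kappa H(t_{j_i})\big]\ge-H(t).$$

Indeed, (E1) follows from Lemma 2.1. Event (E2) follows from Lemma 2.2(a) and Proposition 3.1(b) by a union bound, since $R(2t_J)=e^{o(t)}$.

For (E3), round the $s_i$ up to integers. This leaves polynomially many choices of the parameters. The edge class with index $j$ has intensity at most $\exp(-\kappa H(t_j)+o(H(t)))$. Also $g(\lceil s\rceil)\le\exp(H(s)+o(H(t)))$, uniformly in $s\le t_{J+1}$. By Lemma 2.4, each choice violating the inequality is realized with probability at most $e^{-H(t)/2}$.

We show that on these events the origin lies on no bigeodesic. Suppose that it does.

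**Long edges.** For $0\le j\le J$, let $I_j$ be the maximal subpath of the bigeodesic that contains $0$ and has only edges of length at most $R(t_j)$. We claim that
$$I_j\text{ is finite and has passage time at most }t_{j+1}. \tag{5.1}$$
To see this, grow $I_j$ from $\{0\}$ one edge at a time. If the current subpath has passage time at most $t_{j+1}$, then by (E1) the next one lies in $Q(0,t^2R(t_j)/2)$. It is a geodesic, so by (E2) its passage time is again at most $t_{j+1}$. Now (E1) also bounds the number of steps.

Let $e_j^+$ and $e_j^-$ be the two edges of the bigeodesic adjacent to $I_j$. They are longer than $R(t_j)$. By (E2) they satisfy $W_e\le w(\|e\|)$.

**A multiplicative inequality.** Fix one side and omit the sign. Put $V_0=H(t)+H(s)$, where $s$ is the passage time of the stretch from $0$ to $e_0$. Then $V_0\le3H(t)$.

If $e_{j+1}=e_j$, put $V_{j+1}=V_j$. Otherwise we say that there is a *switch at level $j$*. Its *duration* is the passage time $s$ of the stretch strictly between $e_j$ and $e_{j+1}$, and we put
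$$V_{j+1}=V_j-\kappa H(t_j)+H(s).$$

Apply (E3) to the path from $0$ through $e_j$. Give $e_j$ the index $j$, and give each earlier edge $e_i$ the level of its switch. This yields
$$V_j\ge\kappa H(t_j). \tag{5.2}$$

If $V\ge p>0$ and $y\ge0$, then $V-p+yp\le V\max\{1,y\}$. So at a switch,
$$\frac{V_{j+1}}{V_j}\le\max\Big\{1,\frac{H(s)}{\kappa H(t_j)}\Big\}\le\max\Big\{1,\frac{D_0s}{t_j}\Big\}^\eta .$$
On each side, (5.2) gives $V_J/V_0\ge\kappa M^\eta/(3\Omega)$.

List the switches of *both* sides that satisfy $D_0s>t_j$, in order of level. Denote their levels by $j_1\le\dots\le j_k$ and their durations by $s_1,\dots,s_k$. Multiplying the bounds for the two sides, we get
$$\prod_{i=1}^k\frac{D_0s_i}{t_{j_i}}\ge\Big(\frac\kappa{3\Omega}\Big)^{2/\eta}M^2. \tag{5.3}$$
In particular $k\ge1$ when $M$ is large.

**The contradiction.** Let $S_i=s_1+\dots+s_i$. The first $i$ stretches are disjoint parts of $I_{j_i+1}$. So (5.1) gives $S_i\le(1+\varepsilon)^2t_{j_i}$, and the $i$th factor in (5.3) is at most $Ds_i/S_i$.

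For $i\ge2$ put $q_i=S_i/S_{i-1}$. Since $(q-1)/q^3\le4/27$ for all $q\ge1$,
$$\frac{Ds_i}{S_i}=D\Big(1-\frac1{q_i}\Big)\le\min\Big\{D,\frac{4D}{27}q_i^2\Big\}\le q_i^{2-\delta}.$$
Here $\delta\in(0,1)$ is chosen so that $D^{\delta/2}(4D/27)^{1-\delta/2}\le1$, which is possible because $4D/27<1$.

We have $S_1>t/D_0$ and $S_k\le(1+\varepsilon)^2Mt$. The product in (5.3) is therefore at most $D(DM)^{2-\delta}$. This contradicts (5.3) once $J$ is large.

Thus the origin almost surely lies on no bigeodesic, and the same holds for every vertex. ∎

## 6. Absence of Bigeodesics for $\alpha>3d/2$

The argument of this section resembles the use of transit nodes in Aldous's random road networks [1]. Assume $\alpha<2d+2$, and put
$$\beta=(\alpha-2d-1)_+<1,\qquad A=9+4\alpha,\qquad n=\ell^{1+\beta+A\varepsilon}.$$
Here $\varepsilon>0$ is small and fixed, and $\ell\to\infty$. In particular $2n\le\ell^2$. Call an edge *short* if its length is at most $\ell$, and *long* otherwise. Let $\pi^\ell(u,v)$ be the fastest path of short edges from $u$ to $v$.

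**Lemma 6.1.** *With high probability, no geodesic starting at $0$ consists of short edges and has total length at least $n$.*

*Proof.* Assume (2.1), and suppose that $\pi$ is such a geodesic. We may take its total length to be at most $2n$.

If $\alpha\le2d$, then $\pi$ has passage time at most $\ell^{2\varepsilon}$ and at least $\ell^{A\varepsilon}$ edges. Lemma 2.1 excludes this with high probability.

Let $\alpha>2d$. By Lemma 2.5 we may assume that $\pi$ has passage time at least $n\ell^{\gamma-1-\varepsilon}$. Put $L=\ell^{1+4\varepsilon}$. Cut $\pi$ into consecutive pieces, ending each piece as soon as its total length reaches $L$. There are at most $3n/L$ pieces, each of total length at most $2L$.

Call a piece *slow* if its passage time is at least $\ell^{\gamma+2\varepsilon}$. The other pieces take total time at most $3n\ell^{\gamma-1-2\varepsilon}$. By (2.1), each piece takes time at most $\ell^{\gamma+6\varepsilon}$. Also by (2.1), two vertices of $\pi$ at distance at most $4\ell$ are joined in time less than $\ell^{\gamma+2\varepsilon}$. We conclude that:

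1. there are at least $N=n\ell^{-1-8\varepsilon}$ slow pieces;
2. the two ends of a slow piece are more than $4\ell$ apart, and so are the starting points of different slow pieces.

For a slow piece from $x$ to $y$, call each edge between $Q(x,\ell)$ and $Q(y,\ell)$ a *bypass*. No bypass has passage time at most $\ell^\gamma$. Otherwise (2.1) would give $T(x,y)\le2\ell^{\gamma+\varepsilon}+\ell^\gamma$, and the piece would not be a geodesic.

Now condition on the short edges only. The path $\pi$ must be one of the at most $Cn^d$ paths $\pi^\ell(0,v)$ with $\|v\|\le2n$. These paths, their slow pieces and their bypasses are determined by the conditioning. A path with properties 1 and 2 has at least $cN\ell^{2d}$ distinct bypasses, all long and of length at most $3L$. The conditional probability that none of them has passage time at most $\ell^\gamma$ is at most
$$\exp\big(-cN\ell^{2d+\gamma}L^{-\alpha}\big)=\exp(-c\ell^\varepsilon),$$
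where we used $\beta+\gamma=\alpha-2d$. A union bound over $v$ finishes the proof. ∎

**Proof of Theorem 1.2.** For $4d/3\le\alpha\le3d/2$, combine Theorem 1.3(2) with (4.4) and the monotonicity of $\Psi$. Now let $\alpha>3d/2$.

Suppose that $0$ lies on a bigeodesic. Let $u$ and $v$ be the ends of its maximal subpath of short edges containing $0$. By Lemma 6.1, (2.1) and Lemma 2.1, the following hold outside an event of probability $o(1)$.

* We have $\|u-v\|\le2n$. The path $\pi^\ell(u,v)$ contains $0$ and has at most $m=3Kn^{\gamma+\varepsilon}$ vertices.
* There are two distinct long edges $e$, one at $u$ and one at $v$, with $W_e\le\|e\|^{\gamma+\varepsilon}$.

For fixed $u$ and $v$, the first event depends only on short edges. The second is independent of it, and has probability at most $C\ell^{2(d+\gamma+\varepsilon-\alpha)}$.

Write $|\pi|$ for the number of vertices of $\pi$. By translation invariance, the probabilities of the first event sum over $(u,v)$ to
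$$\sum_{\|z\|\le2n}\mathbb E\big[\,|\pi^\ell(0,z)|\,;\ |\pi^\ell(0,z)|\le m\big]\le Cn^dm.$$
Therefore
$$\mathbb P(0\text{ lies on a bigeodesic})\le o(1)+C\ell^{E+O(\varepsilon)},$$
where
$$E=(d+\gamma)(1+\beta)+2(d+\gamma-\alpha)=\begin{cases}3d-2\alpha,&\alpha\le2d,\\ \alpha-3d,&2d<\alpha\le2d+1,\\(d-1)(\alpha-2d-2),&\alpha>2d+1.\end{cases}$$
In all remaining cases of the theorem, $E<0$. Choose $\varepsilon$ small and let $\ell\to\infty$. ∎

## 7. Competition in the Super-linear and Linear Growth Regimes

### 7.1. Proof of Theorem 1.4(2)

Here $\gamma=\alpha-2d\in(0,1)$. We create a bottleneck at infinitely many scales, a strategy used to prove confluence of geodesics in continuum random metrics [16, 10].

Fix $\Lambda\ge1$. A *$\Lambda$-ray* is an infinite self-avoiding path each of whose finite subpaths, say from $x$ to $y$, has passage time at most $\Lambda T(x,y)$. We will prove that
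$$\text{almost surely, any two $\Lambda$-rays have infinitely many common vertices.} \tag{7.1}$$

This implies the result. By (4.5), every edge of an infection path is $\Lambda$-direct, and every infinite infection path is a $\Lambda$-ray. By Lemma 2.3 and König's lemma, two types that each infect infinitely many vertices would give two disjoint $\Lambda$-rays. For $\Lambda=1$, (7.1) and uniqueness of geodesics show that all rays coalesce, and that two rays from the same vertex coincide.

**A typical configuration.** We first note that, for $\rho\ge1$,
$$\mathbb P\Big(\max_{y\in Q(0,\rho)}T(0,y)>s\rho^\gamma\Big)\le Ce^{-cs}. \tag{7.2}$$
To see this, let $2^{k-1}\le\rho<2^k$. Obtain $y_j$ by rounding the coordinates of $y$ toward zero to multiples of $2^j$, so that $y_0=y$ and $y_k=0$. There are at most $C2^{d(k-j)}$ possible pairs $(y_j,y_{j+1})$. By Lemma 2.2(b), except with probability $Ce^{-cs}$, all these pairs satisfy $T(y_j,y_{j+1})\le C(s+k-j)2^{j\gamma}$. Summing over $j$ gives (7.2).

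We claim that there are constants $b,A,\xi>0$ such that, for all large $n$, the following hold together with probability at least $1/2$.

1. $T(0,z)>6\Lambda bn^\gamma$ for all $z\notin Q(0,n)$.
2. No $\Lambda$-direct edge joins $Q(0,n)$ to the complement of $Q(0,An)$.
3. $T(x,y)\le bn^\gamma$ whenever $x,y\in Q(0,An)$ and $\|x-y\|\le\xi n$.

For property 1, stop a path when it first leaves $Q(0,n)$. If its edges all have length at most $n$, apply Lemma 2.5 with $\ell=n$. Otherwise, note that the expected number of edges meeting $Q(0,n)$ with length above $n$ and passage time at most $6\Lambda bn^\gamma$ is at most $Cb$. So property 1 fails with probability at most $Cb$.

By Lemmas 2.2 and 2.3, property 2 fails with probability at most $C(A-1)^{-d}$. By (7.2), property 3 fails with probability at most $C(A/\xi)^d\exp(-cb\xi^{-\gamma})$. Choose $b$ small and $A$ large, and then $\xi$ small.

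**Adding a bottleneck.** Put $C_0=Q(0,\xi n/2)$. Partition the shell $Q(0,An)\setminus Q(0,n)$ into sets $C_1,\dots,C_k$, each of diameter at most $\xi n$ and with at least $cn^d$ vertices. The Voronoi cells of a maximal $\xi n/2$-separated subset will do. The number $k$ is bounded in $n$.

Realize $W_e$ as the first point of a Poisson process on $\{e\}\times[0,\infty)$ of rate $\|e\|^{-\alpha}$. For $i\in\{0,2,\dots,k\}$, let $\mathcal S_i$ be the set of pairs $(e,s)$ such that $e$ joins $C_i$ to $C_1$ and $s\le bn^\gamma$. These sets are disjoint. Their intensity measures satisfy $\mu_i\ge cn^{2d-\alpha+\gamma}=c$.

Add to each $\mathcal S_i$ one independent point, distributed according to the normalized intensity. Let $e_*$ be the edge of the point added to $\mathcal S_0$. Suppose that the original configuration has properties 1–3. In the new configuration, every vertex of $C_0$ is joined to every vertex of the shell within time $5bn^\gamma$.

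Consider a $\Lambda$-ray of the new configuration starting at $x\in C_0$. Let $f$ be its first edge leaving $Q(0,n)$, and let $z$ be the outer end of $f$. Suppose that $f\ne e_*$. All other modified edges lie outside $Q(0,n)$, so the part of the ray from $x$ to $z$ is unmodified.

Adding points only decreases $T$, so $f$ was $\Lambda$-direct in the original configuration. By property 2, $z$ lies in the shell. Hence the part of the ray from $x$ to $z$ has passage time at most $5\Lambda bn^\gamma$. In the original configuration this gives $T(0,z)\le6\Lambda bn^\gamma$, contradicting property 1. Therefore $f=e_*$.

Let $E_n$ be the event that some vertex outside $Q(0,n)$ lies on every $\Lambda$-ray starting in $Q(0,\xi n/2)$. We have shown that the new configuration belongs to $E_n$ with probability at least $1/2$. Let $N_i$ be the number of Poisson points in $\mathcal S_i$. By the Mecke formula [22, Chapter 4], the law of the new configuration has density $\prod_iN_i/\mu_i$ with respect to the original law. The Cauchy–Schwarz inequality gives
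$$\frac14\le\mathbb P(E_n)\prod_i\Big(1+\frac1{\mu_i}\Big).$$

So $\mathbb P(E_n)\ge c$, and $E_n$ occurs infinitely often with positive probability. On that event any two $\Lambda$-rays have infinitely many common vertices. This last property is translation invariant, which proves (7.1). ∎

### 7.2. Proof of Theorem 1.4(3)

We follow [14]. Let $e_1$ be the first unit vector. By the subadditive ergodic theorem, $T(0,ne_1)/n$ converges in $L^1$ to a constant $\nu$. By the linear growth theorem of [11], $\nu>0$ for $\alpha>2d+1$. Choose $x=ne_1$ with $\mathbb E|T(0,x)-n\nu|\le0.1\,n\nu$, and place the sources at $0$ and $x$.

Let $Y_k=T(0,kx)-T(x,kx)$, so that $Y_k\le T(0,x)$. By translation invariance, $\mathbb EY_1+\dots+\mathbb EY_k=\mathbb ET(0,kx)\sim kn\nu$. Hence for infinitely many $k$,
$$0.9\,n\nu\le\mathbb EY_k\le n\nu\,\mathbb P(Y_k>0)+0.1\,n\nu .$$
It follows that, with probability at least $0.8$, $Y_k>0$ for infinitely many $k$. On that event the type started at $x$ infects infinitely many vertices. By symmetry the same holds for the other type, so coexistence has probability at least $0.6$.

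Coexistence yields two disjoint rays, and by ergodicity such rays exist almost surely. ∎

## Bibliography

[1] Aldous, D. Scale-invariant random spatial networks. *Electron. J. Probab.* **19** (2014).

[2] Alexander, K. S. Geodesics, bigeodesics, and coalescence in first passage percolation in general dimension. *Electron. J. Probab.* **28** (2023).

[3] Arratia, R.; Garibaldi, S.; Hales, A. W. The van den Berg–Kesten–Reimer operator and inequality for infinite spaces. *Bernoulli* **24** (2018).

[4] Balázs, M.; Busani, O.; Seppäläinen, T. Non-existence of bi-infinite geodesics in the exponential corner growth model. *Forum Math. Sigma* **8** (2020).

[5] Basu, R.; Hoffman, C.; Sly, A. Nonexistence of bigeodesics in planar exponential last passage percolation. *Comm. Math. Phys.* **389** (2022).

[6] Benjamini, I.; Tessera, R. First passage percolation on a hyperbolic graph admits bi-infinite geodesics. *Electron. Commun. Probab.* **22** (2017).

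[7] Biskup, M. On the scaling of the chemical distance in long-range percolation models. *Ann. Probab.* **32** (2004).

[8] Biskup, M.; Krieger, A. Arithmetic oscillations of the chemical distance in long-range percolation on $\mathbb Z^d$. arXiv:2112.12365.

[9] Biskup, M.; Lin, J. Sharp asymptotic for the chemical distance in long-range percolation. *Random Structures Algorithms* **55** (2019).

[10] Blanc, G.; Curien, N.; Kahn, J. Geodesics in planar Poisson roads random metric. Preprint (2024).

[11] Chatterjee, S.; Dey, P. S. Multiple phase transitions in long-range first-passage percolation on square lattices. *Comm. Pure Appl. Math.* **69** (2016). arXiv:1309.5757.

[12] Chatterjee, S.; Dey, P. S. Scaling limit and universality for one-dimensional long-range first-passage metric in the linear-growth regime. arXiv:2610.37180.

[13] Damron, M.; Hanson, J. Bigeodesics in first-passage percolation. *Comm. Math. Phys.* **349** (2017).

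[14] Garet, O.; Marchand, R. Coexistence in two-type first-passage percolation models. *Ann. Appl. Probab.* **15** (2005).

[15] Gouéré, J.-B.; Marchand, R. Continuous first-passage percolation and continuous greedy paths model: linear growth. *Ann. Appl. Probab.* **18** (2008).

[16] Gwynne, E.; Miller, J. Confluence of geodesics in Liouville quantum gravity for $\gamma\in(0,2)$. *Ann. Probab.* **48** (2020).

[17] Häggström, O.; Pemantle, R. First passage percolation and a model for competing spatial growth. *J. Appl. Probab.* **35** (1998).

[18] Häggström, O.; Pemantle, R. Absence of mutual unbounded growth for almost all parameter values in the two-type Richardson model. *Stochastic Process. Appl.* **90** (2000).

[19] Hallatschek, O.; Fisher, D. S. Acceleration of evolutionary spread by long-range dispersal. *Proc. Natl. Acad. Sci. USA* **111** (2014).

[20] Hoffman, C. Coexistence for Richardson type competing spatial growth models. *Ann. Appl. Probab.* **15** (2005).

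[21] Kesten, H. Aspects of first passage percolation. *École d'Été de Probabilités de Saint-Flour XIV*, Springer, 1986.

[22] Last, G.; Penrose, M. *Lectures on the Poisson Process*. Cambridge University Press, 2018.

[23] Licea, C.; Newman, C. M. Geodesics in two-dimensional first-passage percolation. *Ann. Probab.* **24** (1996).

[24] Martin, J. B. Linear growth for greedy lattice animals. *Stochastic Process. Appl.* **98** (2002).

[25] OpenAI. No bigeodesics in planar first-passage percolation. Preprint, github.com/openai/math (2026).

[26] Paulose, J.; Hallatschek, O. The impact of long-range dispersal on gene surfing. *Proc. Natl. Acad. Sci. USA* **117** (2020).

[27] Trapman, P. The growth of the infinite long-range percolation cluster. *Ann. Probab.* **38** (2010).
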